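\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate,url,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\bA}{{\mathbb{A}}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\git}{/\!\!/}
\newcommand{\dto}{\dashrightarrow}

\begin{document}
\title{Weak factorization for toroidal and semistable families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By \cite{AK}, \cite{ATW-relative} and \cite{ALT}, a family of varieties in characteristic 0 has a toroidal model over a modification of its base, and a semistable model over an alteration. The weak factorization theorem connects two such models, but passes through families which need be neither toroidal nor semistable. We prove weak factorization within each of the two classes, for bases and fibers of any dimension. After modifying the base, a birational map of toroidal families factors into smooth blowups and blowdowns of \emph{toroidal} families. After altering the base, it factors into smooth blowups, blowdowns and toroidal flops of \emph{semistable} families. In particular semistable reduction is unique up to base change and these moves.
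\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setup}

Fix an algebraically closed field $k$ of characteristic 0. A \emph{toroidal variety} $(X,E)$ is a pair which is \'etale locally a toric variety with its toric boundary. We view it as a logarithmic scheme. A \emph{toroidal modification} is a projective birational morphism which, \'etale locally on the target, comes from a subdivision of a cone; equivalently, it is \'etale locally the normalized blowup of a monomial ideal. Toroidal modifications are log \'etale, and are stable under composition and saturated pullback.

A \emph{base} is a smooth quasi-projective variety $B$ with a simple normal crossings (snc) divisor $D$. For a dominant morphism $X\to B$ write $\partial X$ for the reduced preimage of $D$. A \emph{toroidal family} is a projective surjective morphism $X\to B$ with connected fibers, such that $X$ is a smooth variety, $\partial X$ has normal crossings, and $(X,\partial X)\to(B,D)$ is log smooth. It is \emph{semistable} if at every closed point there are \'etale local parameters $z_i$ on $X$ and $t_1,\ldots,t_m$ on $B$ with
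\begin{equation}\label{Eq:semistable}
D=V(t_1\cdots t_r),\qquad t_j=\prod_{i\in I_j}z_i .
\end{equation}
Here the sets $I_j$ are nonempty and disjoint, and $|I_j|=1$ for $j>r$. We call $z_i$ a \emph{boundary coordinate} if $i\in I_1\cup\dots\cup I_r$, and a \emph{free coordinate} if $i$ lies in no $I_j$.

A \emph{toroidal center} in a toroidal family $X$ is a smooth closed subscheme, possibly disconnected, which is \'etale locally of the form
\begin{equation}\label{Eq:center}
V(s_1,\ldots,s_a,\ x_1,\ldots,x_b).
\end{equation}
The $x_i$ define branches of $\partial X$, and the $s_i$ define the remaining branches of a normal crossings divisor $E\supset\partial X$ such that $(X,E)$ is log smooth over $B$. These centers are submonomial in the sense of \cite{ATW-relative}. A \emph{toroidal factorization} of a birational map over $B$ is an expression of it as a composite
$$V_0\dto V_1\dto\cdots\dto V_l,$$
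where every $V_j$ is a toroidal family and every arrow, or its inverse, is the blowup of a toroidal center.

A \emph{base change} is a projective alteration $B'\to B$ of bases such that $D'$ contains the preimage of $D$. We write $X_{B'}$ for the saturated pullback of a toroidal family $X$. It is the normalization of the main component of $X\times_BB'$, and $(X_{B'},\partial X_{B'})$ is log smooth over $B'$. It may be singular. A \emph{smooth model} of $X$ over $B'$ is a toroidal modification of $X_{B'}$ with smooth source; it is again a toroidal family. A \emph{semistable model} is a smooth model which is semistable.

\subsection{Results}
Let $\phi\colon X_1\dto X_2$ be a birational map of toroidal families over $B$. Let $U$ be the largest open subset of $X_1\smallsetminus\partial X_1$ on which $\phi$ is an open immersion. For a base change $B'\to B$ put $U'=U\times_B(B'\smallsetminus D')$.

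\begin{theorem}\label{Th:toroidal}
There is a \emph{birational} base change $B'\to B$ such that, for any smooth models $X_1',X_2'$ of $X_1,X_2$ over $B'$, the induced map has a toroidal factorization
$$X_1'=V_0\dto V_1\dto\cdots\dto V_l=X_2'$$
over $B'$. Moreover:
\begin{enumerate}[\rm(i)]
\item For some $j_0$, the maps $V_j\dto X_{1,B'}$ with $j\le j_0$ and $V_j\dto X_{2,B'}$ with $j\ge j_0$ are morphisms.
\item The variety $U'$ is open in every $V_j$, and is disjoint from the centers.
\item If $\phi$ is an isomorphism over an open subset $B^\circ\subset B\smallsetminus D$, then $B'\to B$ is an isomorphism over $B^\circ$, and $B^\circ\subset B'\smallsetminus D'$.
\end{enumerate}
\end{theorem}

The families $V_j$ may fail to be flat, and may have nonreduced fibers, even when $X_1$ and $X_2$ are semistable. To stay among semistable families we use two kinds of moves.

A \emph{semistable blowup} is the blowup of a semistable family along a center which is \'etale locally $V(s_1,\ldots,s_a)$ or $V(s_1,\ldots,s_a,z)$, where the $s_i$ are free coordinates and $z$ is a boundary coordinate. A \emph{toroidal flop} is the birational map between two semistable models, over the same base, of one toroidal family. We will see that it is an isomorphism in codimension 1 and a $K$-equivalence.

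\begin{theorem}\label{Th:semistable}
There is a base change $B'\to B$ over which $X_1$ and $X_2$ have semistable models, and such that for any two such models $X_1',X_2'$ the induced map factors as
$$X_1'=V_0\dto V_1\dto\cdots\dto V_l=X_2',$$
where every $V_j\to B'$ is \emph{semistable}, and every arrow is a semistable blowup, the inverse of a semistable blowup, or a toroidal flop. All arrows are isomorphisms on $U'$.
\end{theorem}

Let $X\to S$ be a projective surjective morphism of quasi-projective varieties with geometrically integral generic fiber. A \emph{semistable reduction} of $X\to S$ is a semistable family, over a projective alteration of $S$, together with a birational map to the pullback of $X$. Existence is the theorem of \cite{ALT}. Theorem \ref{Th:semistable} gives the matching uniqueness statement.

\begin{corollary}\label{Cor:uniqueness}
Let $X_1\to B_1$ and $X_2\to B_2$ be semistable reductions of $X\to S$. Over a common alteration of $B_1$ and $B_2$ they have semistable models, and these are connected by semistable blowups, their inverses, and toroidal flops.
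\end{corollary}

\subsection{Remarks}

When $B$ is a point, Theorem \ref{Th:toroidal} is the projective weak factorization theorem of \cite{AKMW} and \cite{W-toroidal}. When $B$ is a curve it is the version of that theorem with a boundary, because every normal crossings degeneration over a curve is toroidal. For $\dim B\ge2$ normal crossings no longer imply log smoothness, and the absolute theorem does not suffice. We have not found Theorem \ref{Th:semistable} in the literature even for $\dim B=1$, the setting of \cite{KKMS}.

The proofs rest on earlier machinery. Birational cobordisms are due to Morelli \cite{Morelli} and W{\l}odarczyk \cite{W-cobordism}. The particular cobordism we use, its analysis by invariant theory, and the observation that functorial resolution respects every local toric structure are taken from \cite{AKMW}. We resolve the cobordism relative to the base by \cite{ATW-relative}, and we use the functorial absolute factorization of \cite{AT}. Two further points are needed. First, the toric charts in which a wall is crossed are automatically log smooth over the base, because directions coming from the base have weight zero (Lemma \ref{Lem:wall}). Second, after base change the blowup of a toroidal center can be replaced by semistable blowups (Lemma \ref{Lem:blowups}).

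This paper starts from \cite{ATW-functorial}, which makes the base change in relative desingularization functorial for proper families. That construction attaches a toroidal family to a given morphism, and its output changes when the morphism is replaced by a birational one. Theorem \ref{Th:toroidal} describes this change.

We fall short of two stronger statements. Our factorizations are weak, in that blowups and blowdowns alternate. Strong factorization is known for threefolds \cite{TZ}, and for toric varieties if weighted blowups are allowed \cite{AP}; we do not advance it. We also do not know whether, after further base change, the toroidal flops in Theorem \ref{Th:semistable} can be replaced by standard flops.

\section{Locally toroidal modifications}

\subsection{Changing the boundary}
A morphism $f\colon (X,E)\to(B,D)$ of toroidal varieties is log smooth at a closed point $x$ if and only if the map of fibers
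\begin{equation}\label{Eq:Jacobian}
\Omega_B(\log D)\otimes k(f(x))\longrightarrow\Omega_X(\log E)\otimes k(x)
\end{equation}
is injective \cite[Proposition 3.12]{Kato}.

\begin{lemma}\label{Lem:boundary}
Let $X$ be smooth, and let $E\supset E_0\supset\partial X$ be normal crossings divisors. Let $s_1,\ldots,s_a$ define the branches of $E$ at $x$ which are not in $E_0$. Then $(X,E)$ is log smooth over $B$ at $x$ if and only if $(X,E_0)$ is, and $ds_1,\ldots,ds_a$ are linearly independent in the fiber at $x$ of the sheaf of relative logarithmic differentials of $(X,E_0)$ over $B$.
\end{lemma}
\begin{proof}
The $ds_i$ form a basis of the kernel of $\Omega_X(\log E_0)\otimes k(x)\to\Omega_X(\log E)\otimes k(x)$. Apply criterion \eqref{Eq:Jacobian} to both divisors.
\end{proof}

\subsection{Resolution}
We use functorial resolution in the following form \cite[Theorems 3.35 and 3.36]{Kollar}. To a variety $X$ with a proper closed subset $F$ it attaches a projective birational morphism $X^\sharp\to X$, such that $X^\sharp$ is smooth and the preimage of $F$ is an snc divisor. This morphism is an isomorphism over the smooth locus of $X\smallsetminus F$, and its formation commutes with smooth morphisms. For a variety dominating the base we always take $F=\partial X$.

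\begin{lemma}\label{Lem:resolution}
If $(X,E)$ is toroidal and $E\supset\partial X$, then $X^\sharp\to X$ is a toroidal modification of $(X,E)$.
\end{lemma}
\begin{proof}
\'Etale locally $\partial X$ is a union of branches of $E$, so the pair $(X,\partial X)$ is an \'etale pullback of a toric variety $Y$ with a divisor stable under its torus $T$. Apply functoriality to the action and the projection $T\times Y\to Y$. It shows that $T$ acts on $Y^\sharp$, so that $Y^\sharp\to Y$ is toric.
\end{proof}

Let $S$ be a normal variety which is projective and surjective over $B$, with connected fibers. A finite collection of projective birational morphisms $V_i\to S$ is \emph{locally toroidal} if there is an \'etale cover of $S$ by varieties $S_\alpha$, with divisors $E_\alpha\supset\partial S_\alpha$, such that $(S_\alpha,E_\alpha)$ is toroidal and log smooth over $B$, and every $V_i\times_SS_\alpha$ is a toroidal modification of $(S_\alpha,E_\alpha)$. The $E_\alpha$ need not agree on overlaps.

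Such a collection stays locally toroidal if we add the normalized main component of $V_1\times_SV_2$, which locally comes from the common refinement of two subdivisions. By Lemma \ref{Lem:resolution} we may also add any $V_i^\sharp$. Finally, \emph{a smooth member of the collection is a toroidal family.} Indeed it is \'etale locally log smooth over $B$ for some normal crossings divisor containing $\partial V_i$, and Lemma \ref{Lem:boundary} removes the extra branches.

\subsection{Factorization}\label{Sec:factorization}
Let $\pi\colon V'\to V$ be a projective birational morphism of smooth varieties. If $A$ is a $\pi$-ample divisor, then $F=\pi^*\pi_*A-A$ is effective and exceptional, and $-F$ is $\pi$-ample. So for large $m$ the morphism $\pi$ is the blowup of
\begin{equation}\label{Eq:ideal}
\cI=\pi_*\cO_{V'}(-mF),
\end{equation}
an ideal which is trivial wherever $\pi$ is an isomorphism.

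We need the following case of \cite[Theorem 1.3.3]{AT}.

\begin{theorem}[Abramovich--Temkin]\label{Th:AT}
Let $V$ be a smooth $k$-scheme of finite type, and $\cI$ an ideal with nowhere dense zero locus and smooth blowup. One can attach to each such pair a factorization of $\Bl_\cI V\to V$ into blowups and blowdowns of smooth schemes along smooth centers. Each term is the blowup of an ideal on $V$, and these ideals and the centers are trivial over $V\smallsetminus V(\cI)$. The factorization commutes with pullback by surjective smooth morphisms.
\end{theorem}

\begin{proposition}\label{Prop:local}
Let $V_1\to S\leftarrow V_2$ be locally toroidal, with $V_1$ and $V_2$ smooth. Then $V_1\dto V_2$ has a toroidal factorization whose terms are projective over $S$. The centers avoid every common open subset of $V_1\smallsetminus\partial V_1$ and $V_2\smallsetminus\partial V_2$.
\end{proposition}

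\begin{proof}
{\sc Monomial charts.} Let $\Gamma$ be the normalized main component of $V_1\times_SV_2$. It suffices to factor $\pi\colon\Gamma^\sharp\to V$, where $V$ is $V_1$ or $V_2$. Choose $\cI$ as in \eqref{Eq:ideal} and take the factorization of Theorem \ref{Th:AT}. Its centers avoid the stated open sets, since $\pi$ is an isomorphism over them. We show that it is toroidal.

The collection $V_1,V_2,\Gamma^\sharp$ is locally toroidal. Hence each closed point of $V$ has an \'etale neighborhood $V_\alpha$, with an \'etale morphism $c_\alpha\colon V_\alpha\to\bA^n$, with the following property. If $E_\alpha$ is the preimage of the coordinate hyperplanes, then $(V_\alpha,E_\alpha)$ is log smooth over $B$, and $\pi$ pulls back to a toroidal modification of it. The exceptional prime divisors over $V_\alpha$ then define monomial valuations, and $\cI\cO_{V_\alpha}$ is an intersection of valuation ideals of these. After shrinking $V_\alpha$, it is therefore the pullback of a monomial ideal $\cI_\alpha$ on $\bA^n$. Keep finitely many $V_\alpha$ covering $V$.

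{\sc Torus equivariance.} Let $T=\GG_m^n$, and let $Y_\alpha=T\cdot c_\alpha(V_\alpha)$, an open toric subvariety of $\bA^n$. Put $Y=\coprod Y_\alpha$, with the ideal $\cI_Y$ given by the $\cI_\alpha$. We have surjective smooth morphisms
$$V\longleftarrow\coprod_\alpha T\times V_\alpha\longrightarrow Y,$$
the first induced by the projections and the second by $(g,v)\mapsto g\cdot c_\alpha(v)$. As $\cI_Y$ is $T$-stable, $\cI$ and $\cI_Y$ have the same pullback. So $\Bl_{\cI_Y}Y$ is smooth, and the factorizations of $(V,\cI)$ and $(Y,\cI_Y)$ have the same pullback. Restricting to $\{1\}\times V_\alpha$, we see that over $V_\alpha$ our factorization is pulled back from $Y$ by $c_\alpha$.

The action and the projection $T\times Y\to Y$ are also smooth and surjective, so the factorization of $(Y,\cI_Y)$ is $T$-equivariant. Its terms over $Y_\alpha$ are thus smooth toric varieties, and its centers are disjoint unions of orbit closures. It follows that over $V_\alpha$ every term of our factorization is a smooth toroidal modification of $(V_\alpha,E_\alpha)$, and every center is locally an intersection of boundary components. By Lemma \ref{Lem:boundary} the terms are toroidal families and the centers are toroidal centers.
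\end{proof}

\section{Toroidal factorization}
In this section $G=\GG_m$.

\subsection{Relative desingularization}
We use the relative desingularization theorem of \cite[Section 1.2]{ATW-relative}, in its form for schemes, in the following case.

\begin{theorem}[Abramovich--Temkin--W{\l}odarczyk]\label{Th:ATW}
Let $Z$ be a finite disjoint union of smooth varieties, each projective and surjective over $B$, with $\partial Z$ snc. Let $G$ act on $Z$ over $B$, possibly trivially. Let $Z^\circ$ be the open set where $(Z,\partial Z)$ is log smooth over $B$.

There are a birational base change $B'\to B$, a toroidal pair $(Z',E')$ which is projective and log smooth over $B'$, an action of $G$ on $Z'$ over $B'$, and an equivariant birational $B$-morphism $Z'\to Z$, such that the preimage of $Z^\circ$ is its saturated pullback to $B'$. If $Z$ is smooth over an open subset $B^\circ\subset B\smallsetminus D$, then $B'\to B$ is an isomorphism over $B^\circ$, and $B^\circ\subset B'\smallsetminus D'$.
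\end{theorem}

Here the assertions about $Z^\circ$ and $G$ come from functoriality for strict smooth morphisms, applied to $Z^\circ\subset Z$ and to the action and projection $G\times Z\to Z$. The base produced in \cite{ATW-relative} is toroidal. To make it smooth with snc boundary, one takes a toroidal resolution and pulls back.

\subsection{A dominating family}
We return to $\phi\colon X_1\dto X_2$. Let $B^\circ$ be the largest open set as in Theorem \ref{Th:toroidal}(iii).

\begin{lemma}\label{Lem:dominate}
There are a birational base change $B_1\to B$, smooth models $\bar X_1,\bar X_2$ of $X_1,X_2$ over $B_1$, and a toroidal family $\bar X_3$ over $B_1$ with birational morphisms $\bar X_1\leftarrow\bar X_3\to\bar X_2$ resolving $\phi$. Both are isomorphisms over $U_1=U\times_B(B_1\smallsetminus D_1)$, and the base and its boundary are unchanged over $B^\circ$.
\end{lemma}

\begin{proof}
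Let $\Gamma$ be the closure of the graph of $\phi$. Then $\Gamma^\sharp$ contains $U$, which is smooth over $B\smallsetminus D$, and $\Gamma^\sharp$ is smooth over $B^\circ$. Apply Theorem \ref{Th:ATW} to $\Gamma^\sharp$ with the trivial action. We get $B_1$ and $(Z',E')$, with morphisms of toroidal varieties $Z'\to X_{i,B_1}$.

Put $\bar X_i=(X_{i,B_1})^\sharp$ for $i=1,2$. These are smooth models by Lemma \ref{Lem:resolution}. Pulling both toroidal modifications back to $Z'$ gives a toroidal modification $Z''\to Z'$ which maps to $\bar X_1$ and $\bar X_2$. Then $\bar X_3=(Z'')^\sharp$ is a toroidal family by Lemmas \ref{Lem:resolution} and \ref{Lem:boundary}. None of these operations changes $U_1$.
\end{proof}

\subsection{A toroidal cobordism}

\begin{lemma}\label{Lem:cobordism}
There are a birational base change $B'\to B_1$, changing nothing over $B^\circ$, and smooth models $Y_1,Y_2,Y_3$ of $\bar X_1,\bar X_2,\bar X_3$ over $B'$, with the following property. For $i=1,2$ there is a toroidal family $W_i$ over $B'$, with $\partial W_i$ snc and with an action of $G$ over $B'$, such that:
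\begin{enumerate}[\rm(a)]
\item $W_i$ has invariant open subsets $W_i^+$ and $W_i^-$ which are total spaces of line bundles on $Y_3$ and $Y_i$, with $G$ acting on the fibers with weights $1$ and $-1$ respectively.
\item $W_i$ contains $U'\times\PP^1$ as an invariant open subset, and the projection to $U'$ extends to an invariant morphism $W_i\to X_{i,B'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bar X_3=\Bl_{\cI}\bar X_i$ with $\cI$ as in \eqref{Eq:ideal}. Let $t$ be the coordinate on $\PP^1$, with $G$ acting by scaling. Let $C_i$ be the blowup of $\bar X_i\times\PP^1$ along $V(\cI)\times\{0\}$. It contains $U_1\times\PP^1$, and it contains $C_i^-=\bar X_i\times(\PP^1\smallsetminus\{0\})$. For a local section $g$ of $\cI$, the $g$-chart of the blowup of $(\cI,t)$ has coordinate ring $\cO_{\bar X_i}[\cI/g][t/g]$. The union $C_i^+$ of these charts is therefore the total space of a line bundle on $\bar X_3$.

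Resolution commutes with smooth morphisms. So $G$ acts on $C_i^\sharp$, and the preimages of $C_i^+$ and $C_i^-$ in $C_i^\sharp$ are line bundles on the toroidal families $\bar X_3^\sharp$ and $\bar X_i^\sharp$. In particular these preimages are log smooth over $B_1$, as is $U_1\times\PP^1$. Also $C_i^\sharp$ is smooth over $B^\circ$.

Apply Theorem \ref{Th:ATW} to $C_1^\sharp\sqcup C_2^\sharp$, obtaining $B'$ and $Z_1'\sqcup Z_2'$. Set
$$W_i=(Z_i')^\sharp\quad(i=1,2),\qquad Y_i=\big((\bar X_i^\sharp)_{B'}\big)^\sharp\quad(i=1,2,3).$$
By Lemmas \ref{Lem:resolution} and \ref{Lem:boundary}, $W_i$ is a toroidal family and $Y_i$ is a smooth model of $\bar X_i$. Over the log smooth locus of $C_i^\sharp$, the variety $Z_i'$ is the saturated pullback. One more use of the functoriality of resolution gives (a) and (b).
\end{proof}

\subsection{Crossing a wall}
Fix $i$ and write $W=W_i$. We recall the variation of quotients of $W$ from \cite{Thaddeus} and \cite[Section 2]{AKMW}. The construction is local on $B'$, on which $G$ acts trivially.

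Choose a linearized line bundle on $W$ which is ample over $B'$. For $w\in W$ let $w_0$ and $w_\infty$ be the limits of $\lambda w$ as $\lambda\to0$ and $\lambda\to\infty$. For a fixed point $w$ let $\mu(w)$ be the weight of the line bundle at $w$, with the sign chosen so that $\mu(w_0)<\mu(w_\infty)$ for non-fixed $w$. Let $a_0<\dots<a_h$ be the values of $\mu$. For a rational number $a_0<a<a_h$, the open set
$$W^a=\{w:\ \mu(w_0)\le a\le\mu(w_\infty)\}$$
has a good quotient. This quotient is normal, projective over $B'$, and has function field $k(W)^G$. Denote it by $Q_j$ if $a_{j-1}<a<a_j$, and by $S_j$ if $a=a_j$. For $0<j<h$ we have birational morphisms
\begin{equation}\label{Eq:wall}
Q_j\longrightarrow S_j\longleftarrow Q_{j+1}.
\end{equation}
If $\Spec A\subset W^{a_j}$ is the preimage of an affine open subset of $S_j$, then over that subset \eqref{Eq:wall} is, up to exchanging the two sides,
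\begin{equation}\label{Eq:Proj}
\Proj\bigoplus_{n\ge0}A_n\longrightarrow\Spec A_0\longleftarrow\Proj\bigoplus_{n\ge0}A_{-n}.
\end{equation}

The extreme values $a_0$ and $a_h$ are attained only on the two fixed components containing the limits of a general point. By Lemma \ref{Lem:cobordism}(a) these are the zero sections of $W_i^+$ and $W_i^-$. Hence
$$Q_1=Y_3,\qquad Q_h=Y_i.$$
The points of $U'\times G$ are stable for every $a$, so $U'$ is open in every quotient. By Lemma \ref{Lem:cobordism}(b), every quotient maps to $X_{i,B'}$.

\begin{lemma}\label{Lem:wall}
The diagram \eqref{Eq:wall} is locally toroidal over $B'$.
\end{lemma}

\begin{proof}
Let $q\colon W^{a_j}\to S_j$ be the quotient and $p\in S_j$ a closed point. Choose $w\in q^{-1}(p)$ whose orbit $O$ is closed in $W^{a_j}$, and let $H$ be its stabilizer. Let $S_0$ be an affine neighborhood of $p$, with $q^{-1}(S_0)=\Spec A$. By shrinking $S_0$ we may remove any closed invariant subset disjoint from $O$.

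{\sc An equivariant chart.} The components of $\partial W$ are smooth, and they are invariant because $G$ is connected. So those through $w$ have homogeneous local equations $x_1,\ldots,x_b\in A$. After shrinking, $\partial W\cap\Spec A=V(x_1\cdots x_b)$. The ideal of $O$ is homogeneous and contains the $x_l$. Complete $x_1,\ldots,x_b$, by homogeneous elements of this ideal, to a basis of the conormal space of $O$ at $w$. Let $s_1,\ldots,s_a$ be the added elements on which $H$ acts nontrivially, and $y_1,\ldots,y_c$ the other added elements.

If $H=G$, put $u_l=1+y_l$. If $H$ is finite of order $e$, choose $u_0\in A$ of degree $e$ which restricts to an isomorphism $O\to\GG_m$, and shrink so that $u_0$ is a unit. In this case $y_l$ has degree $ed_l$ for an integer $d_l$, and we put $u_l=1+y_lu_0^{-d_l}$. In both cases we may assume that the $u_l$ are units.

The functions $x_l,s_l,u_l$ define an equivariant morphism
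$$\Spec A\longrightarrow P=\bA^{b+a}\times\GG_m^{c'},$$
where $c'$ is $c$ or $c+1$, and $G$ acts on $P$ through its torus. This morphism is \'etale at $w$, and maps $O$ isomorphically onto a closed orbit. By Luna's fundamental lemma \cite{Luna}, after shrinking $S_0$ the morphism $S_0\to P\git G$ is \'etale and
$$\Spec A=S_0\times_{P\git G}P.$$
Now $P\git G$ is a toric variety. Let $E_0\subset S_0$ be the preimage of its toric boundary. The diagram \eqref{Eq:Proj} is the pullback of the same diagram for $k[P]$, which is toric. So both of its arrows are toroidal modifications of $(S_0,E_0)$.

{\sc Logarithmic smoothness.} Let $E=V(x_1\cdots x_bs_1\cdots s_a)$ be the preimage of the toric boundary of $P$. The group $H$ acts on $\Omega_W(\log\partial W)\otimes k(w)$. It fixes pointwise the image of the logarithmic cotangent space of $B'$, since it acts trivially on $B'$. The independent vectors $ds_1,\ldots,ds_a$ span a subrepresentation with no nonzero invariants. These two subspaces therefore meet in zero, and Lemma \ref{Lem:boundary} shows that $(\Spec A,E)$ is log smooth over $B'$ at $w$.

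The torus of $P$ maps onto the torus of $P\git G$, so $q$ maps the complement of $E$ onto the complement of $E_0$. As $E\supset\partial W\cap\Spec A$, we get $E_0\supset\partial S_0$, and we have morphisms of toroidal varieties
$$(\Spec A,E)\longrightarrow(S_0,E_0)\longrightarrow(B',D').$$
The injective map \eqref{Eq:Jacobian} for the composite at $w$ factors through the corresponding map for the second arrow at $p$. So the latter is injective, and $(S_0,E_0)$ is log smooth over $B'$ near $p$.
\end{proof}

\subsection{Proof of toroidal factorization}
Take $B'$ from Lemma \ref{Lem:cobordism}. It satisfies (iii). Fix $i\in\{1,2\}$ and consider the birational maps
$$Y_3\dto Q_1^\sharp\dto Q_2^\sharp\dto\cdots\dto Q_h^\sharp\dto X_i'.$$
We claim that Proposition \ref{Prop:local} applies to each of them. For the first, $Q_1^\sharp=Y_3^\sharp$, and we take $S=Y_3$. For $Q_j^\sharp\dto Q_{j+1}^\sharp$ we take $S=S_j$, using Lemmas \ref{Lem:wall} and \ref{Lem:resolution}. For the last, both $Q_h^\sharp=Y_i^\sharp$ and $X_i'$ are toroidal modifications of $S=X_{i,B'}$.

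We obtain a toroidal factorization of $Y_3\dto X_i'$. Its terms map to $X_{i,B'}$, because each of the varieties $S$ does. Its centers avoid $U'$, which is a common open subset of all the displayed varieties, disjoint from their boundaries. Joining the factorizations for $i=1$ and $i=2$ at $V_{j_0}=Y_3$ proves Theorem \ref{Th:toroidal}.\qed

\section{Semistable factorization}

\subsection{Semistable models}
The polyhedral theorem of \cite{ALT}, combined with the covering construction of \cite{AK}, gives the following. To treat several families at once, one applies it to the union of their cone complexes.

\begin{theorem}[Adiprasito--Liu--Temkin]\label{Th:ALT}
Given finitely many toroidal families over $B$ with snc boundaries, there is a base change $B'\to B$ over which each has a semistable model with snc boundary.
\end{theorem}

For a toroidal family $V$, let $V^\flat\to V$ be the toroidal modification given by barycentric subdivision. Then $V^\flat$ is a toroidal family with snc boundary. Any ideal $(x_1,\ldots,x_b)$ generated by equations of branches of $\partial V$ becomes invertible on $V^\flat$.

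\begin{lemma}
A toroidal flop $V_1\dto V_2$ over $B'$ is an isomorphism over $B'\smallsetminus D'$, a $K$-equivalence, and an isomorphism in codimension 1.
\end{lemma}

\begin{proof}
The $V_i$ are toroidal modifications of one pair $(X_{B'},\partial X_{B'})$, which gives the first claim. Since toroidal modifications are log \'etale, the divisors $K_{V_i}+\partial V_i$ have the same pullback to a common resolution. By \eqref{Eq:semistable}, $\partial V_i$ is the pullback of the divisor $D'$. So the $K_{V_i}$ have the same pullback too. On the common resolution, the divisors exceptional over the smooth variety $V_i$ are those with positive discrepancy, so they are the same for $i=1,2$.
\end{proof}

\subsection{Replacing a blowup}

\begin{lemma}\label{Lem:blowups}
Let $V$ be a toroidal family over $B$, and $V^+\to V$ the blowup of a connected toroidal center $Z$. Let $B'\to B$ be a base change, and $V'$ a semistable model of $V^\flat$ over $B'$ with snc boundary. There is a sequence of semistable blowups of semistable families
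$$V''\longrightarrow\cdots\longrightarrow V',$$
with centers lying over $Z$, such that $V''$ is a semistable model of $V^+$ over $B'$.
\end{lemma}

\begin{proof}
Write $Z$ locally as in \eqref{Eq:center}. The numbers $a$ and $b$ are constant along $Z$. If $a=0$ then $V^+\to V$ is a toroidal modification dominated by $V^\flat$, and we take $V''=V'$. Assume $a>0$ and abbreviate $s=(s_1,\ldots,s_a)$.

{\sc The pulled back center.} Put $\cJ=\cI_Z\cO_{V'}$, and let $N$ be the normalized blowup of $\cJ$. It is the normalized main component of $V'\times_VV^+$. Hence it is the saturated pullback of the toroidal modification $V'\to V_{B'}$ along $V^+_{B'}\to V_{B'}$. In particular $(N,\partial N)$ is a toroidal modification of $V^+_{B'}$.

The sheaf of relative logarithmic differentials of $V'$ over $B'$ is the pullback of that of $V$ over $B$. By Lemma \ref{Lem:boundary}, the $ds_l$ are independent in its fiber at any closed point of $V'$ over $Z$. The differentials of the non-free coordinates in \eqref{Eq:semistable} vanish in this fiber. So we may take the $s_l$ among the free coordinates.

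If $b=0$ then $\cJ=(s)$. Its blowup involves only free coordinates, so it is semistable, and we take $V''=N$. If $b>0$ then $(x_1,\ldots,x_b)\cO_{V'}$ is invertible, so at every point of its zero locus
\begin{equation}\label{Eq:simple}
\cJ=(s,\nu),
\end{equation}
where $s$ consists of free coordinates and $\nu$ is a monomial in the boundary coordinates.

{\sc Lowering the monomial.} The local branches of $V(\cJ)$ are the subvarieties $V(s,z)$, for the boundary coordinates $z$ dividing $\nu$. Each lies in exactly one component of $\partial V'$, and distinct branches at a point lie in distinct components, because $\partial V'$ is snc. Hence any irreducible component $C$ of $V(\cJ)$, with its reduced structure, is smooth and locally of the form $V(s,z)$.

Blow up $C$. On the $z$-chart, the equations \eqref{Eq:semistable} are unchanged and the $s_l/z$ are free coordinates. On the $s_l$-chart, the factor $z$ in \eqref{Eq:semistable} is replaced by the product of the two coordinates $s_l$ and $z/s_l$, and the other ratios $s_{l'}/s_l$ are free. So the blowup is semistable, and its boundary is again snc.

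Divide the pullback of $\cJ$ by the exceptional ideal. The resulting ideal $\cJ'$ is trivial on the $s_l$-charts, and equals $(s/z,\nu/z)$ on the $z$-chart. So it again has the form \eqref{Eq:simple}. Moreover $V(\cJ')$ maps isomorphically onto a strictly smaller closed subscheme of $V(\cJ)$, given near $C$ by $(s,\nu/z)$. By noetherian induction, finitely many repetitions make the ideal trivial. Let $V''$ be the last family. Since $\cJ\cO_{V''}$ is invertible, we have a morphism $V''\to N$.

{\sc Comparison with $N$.} It remains to show that $V''\to N$ is a toroidal modification of $(N,\partial N)$. Work over a small \'etale neighborhood of a point where \eqref{Eq:simple} holds. Listing the coordinates $z$ in the order in which they were removed from $\nu$ gives monomials
$$1=\nu_0\mid\nu_1\mid\cdots\mid\nu_d=\nu .$$
After $e-1$ steps, the ideal $(s,\nu_e)$ equals $\nu_{e-1}\cdot(s/\nu_{e-1},\nu_e/\nu_{e-1})$ on the chart containing the next center, and it is invertible on the other charts. Hence $V''$ is the blowup of $\prod_e(s,\nu_e)$. It is therefore also the normalized blowup of this product on $N$.

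On the open part of $N$ where $\nu$ generates $\cJ\cO_N$, we have $(s,\nu_e)=(\nu_e)$. On the part where $s_l$ generates it, we have $(s,\nu_e)=(s_l,\nu_e)$. There $s_l$ divides $\nu$, so it is invertible away from $\partial N$, and is thus a monomial on the toroidal variety $(N,\partial N)$. So the ideals we blow up on $N$ are monomial, as required.
\end{proof}

\subsection{Proof of semistable factorization}
Theorem \ref{Th:toroidal} gives a birational base change $\tilde B\to B$ and a toroidal factorization $T_0\dto\cdots\dto T_n$ between smooth models of $X_1$ and $X_2$ over $\tilde B$. Blowing up the components of each center one at a time, we may assume that the centers are connected. Apply Theorem \ref{Th:ALT} to $T_0^\flat,\ldots,T_n^\flat$. We get a base change $B'\to\tilde B$ and semistable models $T_j'$ of $T_j^\flat$ with snc boundaries. In particular $T_0'$ and $T_n'$ are semistable models of $X_1$ and $X_2$.

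Suppose $T_{j+1}\to T_j$ is a blowup; the opposite case is symmetric. Lemma \ref{Lem:blowups} gives a sequence of semistable blowups $T''\to T_j'$ with $T''$ a semistable model of $T_{j+1}$. As $T_{j+1}'$ is another such model, the map $T''\dto T_{j+1}'$ is a toroidal flop. For the same reason $X_1'\dto T_0'$ and $T_n'\dto X_2'$ are toroidal flops. Composing these maps gives the required chain. The flops are isomorphisms over $B'\smallsetminus D'$, and the centers lie over centers of the toroidal factorization, so nothing changes on $U'$. This proves Theorem \ref{Th:semistable}.\qed

\begin{proof}[Proof of Corollary \ref{Cor:uniqueness}]
Choose a component of $B_1\times_SB_2$ dominating $S$. Resolve it together with the preimages of the two boundaries, obtaining a base $B$ with base changes to $B_1$ and $B_2$. The toroidal families $(X_{1,B})^\sharp$ and $(X_{2,B})^\sharp$ are both birational to the pullback of $X$, and their semistable models are semistable models of $X_1$ and $X_2$. Apply Theorem \ref{Th:semistable} to them.
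\end{proof}

\end{document}
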